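# A q-analogue of Apéry's theorem: the linear independence of 1, ζ_q(1), ζ_q(2), ζ_q(3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\zeta_q(s)=\sum_{m\ge1}\sigma_{s-1}(m)q^m$. We prove that $1,\zeta_q(1),\zeta_q(2),\zeta_q(3)$ are linearly independent over $\mathbb Q$ whenever $1/q$ is an integer of absolute value at least 2. In particular, $\zeta_q(3)$ is irrational. The same construction shows that the Erdős–Borwein constant is not quadratic and that the sum of the reciprocal cubes of the Fibonacci numbers is irrational.

## 1. Introduction

For $|q|<1$, the $q$-zeta values are
$$\zeta_q(s)=\sum_{m\ge1}\frac{m^{s-1}q^m}{1-q^m}=\sum_{m\ge1}\sigma_{s-1}(m)q^m .$$
For $s\ge2$ one has $(1-q)^s\zeta_q(s)\to(s-1)!\,\zeta(s)$ as $q\to1^-$. See [Z1] for the Diophantine problems they raise.

### Previous results

Let $1/q$ be an integer of absolute value at least 2.

- The number $\zeta_q(1)$ is irrational (Erdős [E], Borwein [Bo], Bundschuh–Väänänen [BV]).
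- The even values are transcendental (Nesterenko [N]).
- For $q>0$, the numbers $1,\zeta_q(1),\zeta_q(2)$ are linearly independent over $\mathbb Q$ (Postelmans–Van Assche [PV]).
- At least one of $\zeta_q(3),\zeta_q(5),\dots,\zeta_q(11)$ is irrational (Krattenthaler–Rivoal–Zudilin [KRZ]). Jouhet and Mosaki [JM] removed $\zeta_q(11)$ from this list.

As noted in [JM], the irrationality of $\zeta_q(3)$ was not known for any such $q$. To my knowledge this has remained so, despite the recent progress on classical zeta values [F, L, FLSZ].

Chowla conjectured that $\zeta_q(1)$ is irrational for every rational $q=a/b$ with $0<|q|<1$. The results of [BV] cover the range $\log|a|/\log|b|<\frac12-\frac1{\pi^2}=0.398\ldots$. The sharper approximations of [Z2] correspond to the bound $0.405\ldots$.

For the Fibonacci numbers $F_k$, the sum $\sum F_k^{-s}$ is irrational for $s=1$ [AJ] and transcendental for even $s$ [DNNS]. I know of no earlier irrationality result for an odd $s\ge3$.

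### New results

**Theorem 1.** *If $1/q$ is an integer of absolute value at least 2, then $1,\zeta_q(1),\zeta_q(2),\zeta_q(3)$ are linearly independent over $\mathbb Q$. In particular, $\zeta_q(3)$ is irrational.*

This is a special case of a criterion over any number field $K$. Normalize $|\cdot|_v$ as the usual absolute value raised to the power $[K_v:\mathbb Q_v]/[K:\mathbb Q]$, and let $h(q)=\sum_v\log\max(1,|q|_v)$ be the Weil height. Put
$$\lambda_1=\frac{13}{60}+\frac{21}{10\pi^2}<0.4295,\qquad \lambda_2=\frac{13}{80}+\frac{21}{4\pi^2}<0.6945,\qquad \lambda_3=\frac9{28}+\frac{131}{22\pi^2}<0.9248 .$$

**Theorem 2.** *Let $s\in\{1,2,3\}$, and let $v_0$ be a place of $K$, archimedean or not. Suppose that $q\in K^\times$ satisfies*
$$-\log|q|_{v_0}>\lambda_s\,h(q).$$
*Then the elements $1,\zeta_q(1),\dots,\zeta_q(s)$ of $K_{v_0}$ are linearly independent over $K$.*

**Corollary 3.**

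1. *If $1/q$ is an integer of absolute value at least 2, then $\zeta_q(1)$ is not a quadratic irrational. This applies to the Erdős–Borwein constant $\sum_{m\ge1}1/(2^m-1)$.*
2. *Chowla's conjecture holds for $q=a/b$ whenever $\log|a|/\log|b|\le0.57$, for example for $q=2/5$ and $q=3/7$.*

**Theorem 4.** *Let $\alpha>1$ be a real quadratic unit with conjugate $\beta$. Put $\eta=\alpha\beta\in\{\pm1\}$ and $U_k=(\alpha^k-\beta^k)/(\alpha-\beta)$. For each $\varepsilon\in\{\pm1\}$, the numbers*
$$1,\qquad\sum_{k\ge1}\frac{\varepsilon^k}{U_k},\qquad\sum_{k\ge1}\frac{(\varepsilon\eta)^k}{U_k^3}$$
*are linearly independent over $\mathbb Q$. In particular, $\sum_{k\ge1}F_k^{-3}$ is irrational.*

The estimates below give nothing for $s\ge4$, and they do not prove Chowla's conjecture in full.

### Method

Our argument has a parallel in the treatment of Padé determinants by David, Hirata-Kohno and Kawashima [DHK, §4.1]. They express a determinant through linear functionals and Vandermonde products, and regard the evaluation points as variables. They then compare its degree with its orders at zero and along the loci where two points collide.

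We use Padé interpolation at the $n$ points $1,q,\dots,q^{n-1}$, with $n\to\infty$ and $q$ a variable. These points collide when $q$ is a root of unity, and counting the collisions controls the denominator.

The use of a Hankel determinant of a functional on rational functions, as a polynomial of growing degree in the unknown number, follows Fauzan's work on $\zeta(5)$ [F]; see also [L]. Hankel determinants were applied to $q$-series in [Bé, KRVZ, Z3], and their cyclotomic factors were exploited in [KRVZ]. Our non-vanishing argument is a multipoint version of Kronecker's rationality criterion. No result from these papers is needed in the proofs.

We write $y_+=\max(y,0)$. As usual, $\Phi_d$ is the $d$-th cyclotomic polynomial and $\varphi(d)$ is its degree.

## 2. The determinant

Fix $s\ge1$. Let $q,\gamma,X,c_1,\dots,c_s$ lie in a field of characteristic zero, with $q\gamma\ne0$ and $q$ not a root of unity. Put
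$$\rho(x)=\sum_{i=1}^s\frac{c_i}{(1-x)^i},\qquad P(m)=\sum_{i=1}^sc_i\binom{m+i-1}{i-1},\qquad H_j=\sum_{k=1}^j\gamma^k\rho(q^k).$$
Then $P$ is a polynomial of degree less than $s$, and $\rho=P(\theta)\frac1{1-x}$, where $\theta=x\frac d{dx}$. Hence the expansions of $\rho$ at $0$ and at $\infty$ are, respectively,
$$\rho(x)=\sum_{m\ge0}P(m)x^m,\qquad \rho(x)=-\sum_{m<0}P(m)x^m. \tag{1}$$

Define a linear functional $\nu$ by
$$\nu(x^m)=\frac{P(m)\gamma q^m}{1-\gamma q^m},\qquad \nu\Big(\frac1{1-q^jx}\Big)=\gamma^{-j}(X-H_j)\quad(j\ge0). \tag{2}$$
We use it in two settings.

- **(Z)** Here $\gamma=q$, only exponents $m\ge0$ are allowed in (2), and $u_n=0$.
- **(F)** Here $\gamma\notin q^{\mathbb Z}$, all $m\in\mathbb Z$ are allowed, and $u_n=\lfloor n/2\rfloor$.

In both settings, put
$$D_n(x)=\prod_{j=0}^{n-1}(1-q^jx),\qquad M_n=x^{u_n}D_n,\qquad \langle f,g\rangle=\nu(fg/M_n),$$
$$\Delta_n=\det\big(\langle x^a,x^b\rangle\big)_{0\le a,b<n}.$$
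The determinant is unchanged if the monomials indexing its rows, or its columns, are replaced by monic polynomials of the same degrees.

**Lemma 5 (non-vanishing).** *Suppose that the field is a completion of a number field, that $|q|<1$, $|\gamma|<1$, $\rho\ne0$, and that $X=\sum_{k\ge1}\gamma^k\rho(q^k)$. Then $\Delta_n\neq0$ for infinitely many $n$.*

*Proof.* For $|z|<1/|q|$, let
$$G(z)=\sum_{k\ge1}\gamma^k\rho(q^kz)=\sum_{m\ge0}\nu(x^m)z^m .$$
Then $G(z)-\gamma G(qz)=\gamma\rho(qz)$, and the right side has exactly one pole, at $1/q$. If $G$ were rational, it would therefore have poles in $q^{\mathbb Z}$. Let $q^a$ and $q^b$ be those with the least and greatest exponent. The left side would have poles at both $q^{a-1}$ and $q^b$, which is impossible. So $G$ is not rational.

Put $C(y)=y^{-1}G(1/y)$. The hypothesis on $X$ gives
$$C(q^{-j})=\nu\Big(\frac1{q^{-j}-x}\Big)\qquad(j\ge0). \tag{3}$$

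Suppose that $\Delta_n=0$ for all $n\ge n_0$. For each such $n$, choose a polynomial $f_n\ne0$ of degree less than $n$ with $\nu(x^bf_n/M_n)=0$ for $0\le b<n$. With $\nu$ acting on the variable $x$, define the polynomial
$$f_n^*(y)=\nu\left(\frac{M_n(y)f_n(x)-f_n(y)M_n(x)}{(y-x)M_n(x)}\right).$$
By (3), the function $f_nC+f_n^*$ vanishes at $y=q^{-j}$ for $0\le j<n$. Expanding $1/(y-x)$ in powers of $1/y$ gives
$$f_nC+f_n^*=M_n(y)\sum_{b\ge n}\nu(x^bf_n/M_n)\,y^{-b-1}=O(y^{u_n-1})\qquad(y\to\infty). \tag{4}$$

Let $g=f_nM_{n+1}/M_n$, a polynomial of degree at most $n+1$. Direct substitution gives
$$\frac{(f_nf_{n+1}^*-f_{n+1}f_n^*)(y)}{M_n(y)}=\nu\left(\frac{f_{n+1}(x)}{M_{n+1}(x)}\cdot\frac{g(y)-g(x)}{y-x}\right)-\nu\left(\frac{f_n(x)}{M_n(x)}\cdot\frac{f_{n+1}(y)-f_{n+1}(x)}{y-x}\right).$$
The two difference quotients have degrees at most $n$ and $n-1$ in $x$, so both terms vanish. Thus the rational function $\Psi=f_n^*/f_n$ does not depend on $n\ge n_0$.

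The function $C+\Psi$ is meromorphic at infinity. It is nonzero, since $C$ is not rational. By (4), $\deg f_n\le u_n+O(1)\le n/2+O(1)$. On the other hand, $C+\Psi$ has neither a zero nor a pole at $q^{-j}$ for all $j$ beyond some fixed bound. So $f_n$ has at least $n-O(1)$ zeros. This is a contradiction for large $n$. ∎

## 3. Collisions at roots of unity

Write $u=u_n$. Partial fractions give
$$\langle f,g\rangle=B(f,g)+\sum_{j=0}^{n-1}\omega_j\,f(q^{-j})g(q^{-j}),\qquad \omega_j=\frac{q^{ju}\gamma^{-j}(X-H_j)}{\prod_{0\le i<n,\ i\ne j}(1-q^{i-j})}, \tag{5}$$
where $B(f,g)$ is $\nu$ applied to the Laurent polynomial part of $fg/M_n$. We also write $B$ for the matrix $(B(x^a,x^b))_{0\le a,b<n}$.

For $k\ge0$, the Laurent polynomial part of $x^k/D_n$ is the Euclidean quotient. For $k<0$, it is the principal part at $0$. The leading and constant coefficients of $D_n$ are units of $\mathbb Z[q^{\pm1}]$. Hence every entry in row $a$ of $B$ is a $\mathbb Z[q^{\pm1}]$-linear combination of the $\nu(x^m)$ with
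$$0\le m<a-u\qquad\text{or}\qquad a-u\le m<0. \tag{6}$$

For $S\subseteq\{0,\dots,n-1\}$, put
$$T_S=\prod_{j\in S}\omega_j\prod_{i,j\in S,\ i<j}(q^{-i}-q^{-j})^2 .$$

**Lemma 6.** *We have $\Delta_n=\sum_ST_SB_S$, where $B_S$ is a $\mathbb Z[q^{\pm1}]$-linear combination of minors of $B$ of size $n-|S|$. The empty minor is $1$.*

*Proof.* Regard the $\omega_j$ in (5) as independent variables. Each multiplies a matrix of rank one, so the determinant has degree at most one in each.

To find the coefficient of $\prod_{j\in S}\omega_j$, set the other $\omega_j$ equal to zero. Put $\pi_S=\prod_{j\in S}(x-q^{-j})$ and use the monic basis
$$1,\ x,\ \dots,\ x^{|S|-1},\ \pi_S,\ x\pi_S,\ \dots,\ x^{n-|S|-1}\pi_S .$$
The $\omega_j$ now occur only in the upper left block of size $|S|$. There they contribute $V\operatorname{diag}(\omega_j)V^{\mathsf T}$, with $V$ a Vandermonde matrix. The part of the determinant of degree $|S|$ in the $\omega_j$ is therefore $T_SB_S$, where
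$$B_S=\det\big(B(x^a\pi_S,x^b\pi_S)\big)_{0\le a,b<n-|S|}.$$
The Cauchy–Binet formula shows that $B_S$ has the stated form. ∎

For integers $r\ge1$ and $1\le d<n$, define
$$E_r(d)=r(n-d)+\sum_{i\ge1}\big(n-(r+2i)d\big)_+ .$$

**Lemma 7.** *Regard $q,\gamma,X,c_1,\dots,c_s$ as indeterminates. Then $T_S$ is an element of $\mathbb Z[c,X,q^{\pm1},\gamma^{\pm1}]$ divided by a product of powers of the $\Phi_d(q)$ with $d<n$. The exponent of $\Phi_d$ can be taken to be at most*
$$\min\big(|S|+E_s(d),\ E_{s+1}(d)\big).$$

*Proof.* The first assertion is clear from (5). Fix $d<n$. Consider a residue class modulo $d$ having $m$ elements in $\{0,\dots,n-1\}$, of which $l$ lie in $S$.

For $j$ in this class, the product in the denominator of $\omega_j$ contains $\Phi_d$ exactly $m-1$ times. The sum $H_j$ has a pole of order at most $s$ along $\Phi_d$. It has no pole if $j<d$, which holds for one element of the class. The pairs in the class contribute $\Phi_d^{\,l(l-1)}$ to the squared Vandermonde product. So the class contributes at most
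$$l(m-l)+s\min(l,m-1) \tag{7}$$
to the order of the pole.

If $l\le m-1$, put $k=m-1-l$. For every $r$,
$$l(m-1-l)+rl=r(m-1)+\sum_{i=1}^k(m-r-2i)\le \psi_r(m),$$
where $\psi_r(m)=r(m-1)+\sum_{i\ge1}(m-r-2i)_+$. Taking $r=s$ and $r=s+1$ shows that (7) is at most $l+\psi_s(m)$ and at most $\psi_{s+1}(m)$. If $l=m$, then (7) equals $s(m-1)$ and both bounds still hold.

For each integer $k\geq 0$, the sum of $(m-k)_+$ over all classes is $(n-kd)_+$. Hence the sum of $\psi_r(m)$ over all classes is $E_r(d)$. ∎

We use the classical estimates
$$\sum_{d\le y}\varphi(d)\sim\frac{3y^2}{\pi^2},\qquad\sum_{d\le y,\ d\text{ odd}}\varphi(d)\sim\frac{2y^2}{\pi^2}. \tag{8}$$
Partial summation gives $\sum_d\varphi(d)(n-kd)_+\sim n^3/(\pi^2k^2)$ for fixed $k$. This sum is at most $n^3/k^2$ for all $k$ and $n$. By dominated convergence,
$$\sum_{d<n}\varphi(d)E_r(d)=\frac{n^3}{\pi^2}\Big(r+\sum_{i\ge1}\frac1{(r+2i)^2}\Big)+o(n^3). \tag{9}$$
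Note also that $E_r(d)=O(n^2/d)$ for fixed $r$.

## 4. An auxiliary polynomial

In this section we use setting (Z), with $q,X,c_1,\dots,c_s$ indeterminates. Implied constants depend only on $s$. Put
$$\xi(q)=\sum_{k\ge1}q^k\rho(q^k)=\sum_{m\ge1}\frac{P(m-1)q^m}{1-q^m}\in\mathbb Z[c][[q]]. \tag{10}$$
Define
$$e_d=E_s(d)+\min\big(n,2(n-d)\big),\qquad N=2\binom n3+\sum_{j=0}^{n-1}\frac{j(j+3)}2=\frac{n^3}2+O(n^2),$$
$$A_n(c,X,q)=q^N\,\Delta_n\prod_{d<n}\Phi_d(q)^{e_d} .$$
Since $\min(n,2(n-d))=2(n-d)-(n-2d)_+$, the estimates above give
$$\sum_{d<n}\varphi(d)e_d=\kappa_sn^3+o(n^3),\qquad\kappa_s=\frac1{\pi^2}\Big(s+\frac74+\sum_{i\ge1}\frac1{(s+2i)^2}\Big). \tag{11}$$
Finally, set
$$\tau_s=\frac12+\frac1{3s},\qquad\delta_s=\kappa_s+\frac{s}{6(2s+1)} .$$

**Proposition 8.**

1. *$A_n$ belongs to $\mathbb Z[c,X,q]$ and is homogeneous of degree $n$ in $(c,X)$.*
2. *$\operatorname{ord}_qA_n(c,\xi(q),q)\ge\tau_sn^3-O(n^2)$.*
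3. *$\deg_qA_n\le\delta_sn^3+o(n^3)$.*
4. *The sum of the absolute values of the coefficients of $A_n$ is at most $\exp O(n^2\log^3n)$.*

For example, if $s=1$ and $c_1=1$, then $A_2=(1-q)^3X^2-q(1-q)^2X-q^3$. Substituting $X=\zeta_q(1)$ gives $-q^7+O(q^8)$.

In the proof, $r_j(R)$ denotes the coefficient of $1/(1-q^jx)$ in the partial fraction decomposition of $R$.

### Proof of part 1

Homogeneity holds because the values (2) are linear in $(c,X)$.

*Roots of unity.* By (6), the only denominators in row $a$ of $B$, apart from powers of $q$, are the $1-q^k$ with $k\le a$. Thus the entries of $B$ have at most simple poles along $\Phi_d$, and the rows with $a<d$ have none. So $B_S$ has a pole of order at most $\min(n-|S|,(n-d)_+)$.

By Lemmas 6 and 7, $\Delta_n$ has no pole along $\Phi_d$ if $d\ge n$. If $d<n$, its pole has order at most
$$\min\big(n+E_s(d),\ n-d+E_{s+1}(d)\big).$$
The first expression equals $e_d$ for $d\le n/2$, and the second equals $e_d$ for $d\ge n/2$.

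*The point $q=0$.* For every $R$ in the domain of $\nu$, we have in $\mathbb Q[c,X]((q))$ the identity
$$\nu(R)=\sum_{k\ge1}q^k\,(P(\theta)R)(q^k)+(X-\xi)\sum_jq^{-j}r_j(R). \tag{12}$$
Indeed, it reduces to (2) for $R=x^m$ and for $R=1/(1-q^jx)$. Note that $(P(\theta)R)(q^k)$ is the value at $x=1$ of $P(\theta)\big(R(q^kx)\big)$.

Use the basis $\ell_j=D_n/(1-q^jx)$, $0\le j<n$. Evaluating at the points $q^{-i}$ shows that its determinant with respect to the monomials is $\pm\prod_{i<j}(q^i-q^j)$. This has order $\binom n3$ at $q=0$.

For $R=\ell_i\ell_j/D_n$ and $k\ge1$, we have $R(q^kx)\in\mathbb Z[x][[q]]$. So the first sum in (12) has nonnegative order. The second sum is zero if $i\ne j$. If $i=j$, it equals $q^{-j}\ell_j(q^{-j})$, which has order $-j(j+3)/2$. Therefore $\operatorname{ord}_q\Delta_n\ge-N$.

It follows that $A_n$ is a polynomial in $q$. It is also an integer polynomial divided by a product of the monic polynomials $q$ and $\Phi_d(q)$. Its coefficients are therefore integers. ∎

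### Proof of part 2

Put $X=\xi$, so that only the first sum in (12) remains. Index the rows by the monic polynomials
$$g_a(x)=\prod_{i=0}^{a-1}\big(x-q^{1+\lfloor i/s\rfloor}\big),$$
and let $R=g_ax^b/D_n$.

If $1\le k\le a/s$, then $R$ vanishes to order $s$ at $q^k$. The $k$-th term of (12) is then zero, since $\deg P<s$. If $k>a/s$, then $R(q^kx)$ lies in $\mathbb Z[x][[q]]$ and has order in $q$ at least
$$kb+\sum_{i<a}\big(1+\lfloor i/s\rfloor\big)\ge\frac1s\Big(ab+\binom a2\Big).$$
The right side is therefore a lower bound for $\operatorname{ord}_q\langle g_a,x^b\rangle$.

For every permutation $\sigma$ of $\{0,\dots,n-1\}$, the rearrangement inequality gives $\sum_a a\sigma(a)\ge\sum_aa(n-1-a)=\binom n3$. Also $\sum_a\binom a2=\binom n3$. Hence
$$\operatorname{ord}_q\Delta_n\big|_{X=\xi}\ge\frac2s\binom n3 .$$
Adding $N$ proves the claim. ∎

### Proof of part 3

Put $p=1/q$ and work in $\mathbb Q[c,X]((p))$. We need a lower bound for $\operatorname{ord}_p\Delta_n$.

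*A local formula for $\nu$.* For $k\ge0$, let $\Lambda_k(R)$ be the constant term in the Laurent expansion of $P(\theta)\big(R(p^kx)\big)$ in powers of $1-x$. There are elements $Y_j\in\mathbb Q[c,X][[p]]$ such that, for every $R$ in the domain of $\nu$,
$$\nu(R)=-\sum_{k\ge0}p^k\Lambda_k(R)+\sum_jr_j(R)Y_j . \tag{13}$$
For $R=x^m$, both sides equal $P(m)/(p^{m+1}-1)$. For $R=1/(1-q^jx)$, we take (13) as the definition of $Y_j$. This $Y_j$ has nonnegative order in $p$ for three reasons: $\Lambda_j(R)$ is independent of $p$; we have $\Lambda_k(R)=\rho(p^{k-j})$ for $k\ne j$, and $\rho$ is regular at $0$ and $\infty$; and
$$\nu(R)=p^jX-\sum_{k=1}^jp^{j-k}\rho(p^{-k}).$$

Now let $R$ be, up to sign, a product of integer powers of $p$ and of factors $x-p^j$ with $j\geq 0$. Define $V_k(R)$ additively by
$$V_k(p)=1,\qquad V_k(x-p^j)=\min(j,k).$$
Let $o_k(R)$ be the order of $R$ at $x=p^k$. For $j\ne k$, the polynomial $p^kx-p^j$ is $p^{\min(j,k)}$ times a unit of $\mathbb Z[[p,1-x]]$. Therefore
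$$R(p^kx)\in p^{V_k(R)}(1-x)^{o_k(R)}\,\mathbb Z[[p,1-x]] .$$
Suppose that $R$ has only simple poles. Then $\Lambda_k(R)$ and $r_k(R)$ have order at least $V_k(R)$ in $p$, and both vanish if $o_k(R)\ge s$. By (13),
$$\operatorname{ord}_p\nu(R)\ge\min\{V_k(R):\ k\ge0,\ o_k(R)<s\}. \tag{14}$$
We also have
$$V_k(1/D_n)=\binom n2-\sum_{j=0}^{n-1}\min(j,k). \tag{15}$$

*Choice of basis.* Let $n'=\lceil n/2\rceil$, and put $k_i=n-1-2i$ for $0\le i<n'$. Continue the sequence $k_{n'},k_{n'+1},\dots$ by listing the nonnegative integers in nondecreasing order. List an integer $s$ times if it occurs among $k_0,\dots,k_{n'-1}$, and $s+1$ times otherwise. These two multiplicities alternate on $0,\dots,n-1$, so
$$k_i=\frac{i-n'}{s+1/2}+O(1)\qquad(n'\le i<n). \tag{16}$$
For $0\le a<n$, put $f_a=\prod_{i<a}(x-p^{k_i})$ and
$$y_a=\begin{cases}\binom n2-\frac12\big((n-2a)_+\big)^2,&a\le n',\\[2pt] \binom n2+2\sum_{i=n'}^{a-1}k_i,&a>n'.\end{cases}$$
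We claim that
$$2V_k(f_a)+V_k(1/D_n)\ge y_a\qquad\text{whenever }o_k(f_a)\le s. \tag{17}$$

Suppose first that $a\le n'$. Since $2\min(k_i,k)\ge\min(k_i,k)+\min((k_i-1)_+,k)$, we have
$$2V_k(f_a)\ge\sum_{j=(n-2a)_+}^{n-1}\min(j,k).$$
The remaining terms of the sum in (15) add up to at most $\frac12((n-2a)_+)^2$. This proves the inequality in (17) for every $k$.

Suppose next that $a>n'$. For $k<k_a$, the polynomial $f_a$ vanishes to order $s+1$ at $p^k$, so there is nothing to prove. For $k\ge k_a$, we have $V_k(f_a)=V_k(f_{n'})+\sum_{i=n'}^{a-1}k_i$. The claim then follows from the case $a=n'$.

*Conclusion.* If $o_k(f_af_b/D_n)<s$, then both $o_k(f_a)$ and $o_k(f_b)$ are at most $s$. By (14) and (17),
$$\operatorname{ord}_p\langle f_a,f_b\rangle\ge\tfrac12(y_a+y_b).$$
Expanding the determinant and using (16), we obtain
$$\operatorname{ord}_p\Delta_n\ge\sum_{a<n}y_a=\Big(\frac12-\frac1{12}+\frac1{12(2s+1)}\Big)n^3+O(n^2).$$
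Since $\deg_qA_n\le N+\sum_d\varphi(d)e_d-\sum_ay_a$, part 3 follows from (11). ∎

### Proof of part 4

Take complex values with $|c_i|=|X|=1$ and $|q|=1+1/n$. Then
$$\frac1{2n}\le|1-q^k|\le4\qquad(1\le|k|\le n).$$
The roots of $D_n$ lie in the closed unit disc, and its leading coefficient has modulus at least 1. So the quotient of $x^{a+b}$ by $D_n$ has coefficients of modulus at most $4^n$. By (2) and (5), each $|\langle x^a,x^b\rangle|$ is at most $\exp O(n\log n)$. Hence $|\Delta_n|\le\exp O(n^2\log n)$.

The Möbius product formula for $\Phi_d$ gives $|\Phi_d(q)|\le(4n)^{\sigma_0(d)}$. Since $e_d=O(n^2/d)$, we have $\sum_{d<n}e_d\sigma_0(d)=O(n^2\log^2n)$. Also $|q|^N=\exp O(n^2)$.

Thus $|A_n|\le\exp O(n^2\log^3n)$ on this torus. Cauchy's inequality gives the same bound for each coefficient. By parts 1 and 3, there are only $n^{O(1)}$ coefficients. ∎

## 5. Proofs of Theorems 1 and 2 and Corollary 3

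Evaluating the series in (11) gives the following values.

| $s$ | $\kappa_s$ | $\delta_s$ | $\tau_s$ |
|---|---|---|---|
| 1 | $\frac18+\frac7{4\pi^2}$ | $\frac{13}{72}+\frac7{4\pi^2}$ | $\frac56$ |
| 2 | $\frac1{24}+\frac7{2\pi^2}$ | $\frac{13}{120}+\frac7{2\pi^2}$ | $\frac23$ |
| 3 | $\frac18+\frac{131}{36\pi^2}$ | $\frac{11}{56}+\frac{131}{36\pi^2}$ | $\frac{11}{18}$ |

In each case $\delta_s/\tau_s=\lambda_s$. The inequality behind Theorem 1 is $\delta_3=0.5651\ldots<0.6111\ldots=\tau_3$.

*Proof of Theorem 2.* The hypothesis forces $|q|_{v_0}<1$, so $q$ is not a root of unity. Suppose that there is a nontrivial linear relation over $K$.

As $c$ runs over $K^s\setminus\{0\}$, the polynomial $P(m-1)$ runs over all nonzero polynomials in $K[m]$ of degree less than $s$. By (10), we may therefore choose $c\ne0$ such that the sum $X=\xi(q)$, computed in $K_{v_0}$, lies in $K$. Put
$$a_n=A_n(c,X,q)\in K .$$
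By Lemma 5, $a_n\ne0$ for infinitely many $n$. We restrict to these $n$.

Parts 1, 3 and 4 of Proposition 8 give
$$\sum_{v\ne v_0}\log|a_n|_v\le\delta_s\,h(q)\,n^3+o(n^3). \tag{18}$$
Here the fixed numbers $c_i$ and $X$ contribute only $O(n)$, since $A_n$ has degree $n$ in them.

At $v_0$, consider the power series $A_n(c,\xi(z),z)$. By part 2, it vanishes at $z=0$ to order at least $\tau_sn^3-O(n^2)$.

- If $v_0$ is finite, its coefficients have absolute value at most $e^{O(n)}$, and we use the ultrametric inequality.
- If $v_0$ is archimedean, part 4 bounds the series by $e^{o(n^3)}$ on each fixed circle $|z|=r<1$. We apply the Schwarz lemma, let $n\to\infty$, and then let $r\to1$.

In both cases,
$$\log|a_n|_{v_0}\le\tau_sn^3\log|q|_{v_0}+o(n^3). \tag{19}$$
The product formula, together with (18) and (19), yields $0\le\delta_sh(q)+\tau_s\log|q|_{v_0}$. This contradicts the hypothesis. ∎

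*Proof of Theorem 1.* Take $K=\mathbb Q$ and $v_0=\infty$. Then $-\log|q|=h(q)>0$, and $\lambda_3<1$. ∎

*Proof of Corollary 3.* Suppose that $\zeta_q(1)$ lies in a quadratic field $K\subset\mathbb R$. At the corresponding real place, $-\log|q|_{v_0}=\frac12h(q)>\lambda_1h(q)$. This contradicts Theorem 2 and proves part 1.

For part 2, we have $h(q)\le\log|b|$, so $-\log|q|\ge0.43\log|b|>\lambda_1h(q)$. Apply Theorem 2 with $K=\mathbb Q$. ∎

## 6. Proof of Theorem 4

Suppose that there are integers $b_1,b_3,X$, with $(b_1,b_3)\ne(0,0)$, such that
$$X=\sum_{k\ge1}\varepsilon^k\Big(\frac{b_1}{U_k}+\frac{b_3\eta^k}{U_k^3}\Big). \tag{20}$$
Let $K=\mathbb Q(\alpha)$. Use setting (F) with $s=3$ and
$$q=\frac\beta\alpha=\eta\alpha^{-2},\qquad\gamma=\frac\varepsilon\alpha,\qquad\rho(x)=\frac{b_1(\alpha-\beta)}{1-x}+\frac{b_3(\alpha-\beta)^3x}{(1-x)^3}.$$
Then $q$ and $\gamma$ are units, the $c_i$ are algebraic integers, and $\gamma^k\rho(q^k)$ is the $k$-th term of (20).

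By Lemma 5, $\Delta_n\ne0$ for infinitely many $n$. We show that $\Delta_n=0$ for all large $n$.

**The norm of $\Delta_n$.** The terms of (20) are rational. Hence, in both real embeddings of $K$,
$$\nu\Big(\frac1{1-q^jx}\Big)=\sum_{k\ge1}\gamma^k\rho(q^{k+j}). \tag{21}$$
Every real quadratic unit greater than 1 is at least $(1+\sqrt5)/2$, so $\alpha^2>2$.

In the given embedding, $|q|=\alpha^{-2}<\frac12$ and $|\gamma|=\alpha^{-1}$. By (1), the sum (21) equals $\sum_{m\ge0}q^{jm}\nu(x^m)$. In this embedding put $r=\frac12$.

In the other embedding, $|q|=\alpha^2>2$ and $|\gamma|=\alpha$. Thus $|\gamma q^m|<1$ for $m<0$. By (1), the sum (21) equals $-\sum_{m<0}q^{jm}\nu(x^m)$. In this embedding put $r=2$.

In each embedding, it follows that $\nu(R)$ is obtained by applying $\nu$ term by term to the Laurent expansion of $R$ on $|x|=r$. Moreover, $\sum_{m\in\mathbb Z}|\nu(x^m)|r^{-m}$ converges by (2). Cauchy's inequality gives
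$$|\nu(R)|\ll\max_{|x|=r}|R(x)| .$$
On the circle $|x|=r$, we have $|D_n|\ge2^{-n}$ in the first embedding. In the second, $|D_n|\ge\prod_{j<n}|q|^j=\alpha^{n(n-1)}$. So the entries of the determinant are at most $e^{O(n)}$ and $\alpha^{-n^2}e^{O(n)}$, respectively. Therefore
$$|N_{K/\mathbb Q}(\Delta_n)|\le\alpha^{-n^3+O(n^2)} . \tag{22}$$

**The denominator of $\Delta_n$.** Put $u=\lfloor n/2\rfloor$ and
$$\Omega=\prod_{d<n}\Phi_d(q)^{E_4(d)},\qquad\Omega'=\prod_{a=0}^{n-1}\ \prod_{\substack{d\le2|a-u|\\ d\text{ odd}}}\Phi_d(\alpha^{-2}).$$
Both are nonzero algebraic integers. By Lemma 7, every $\Omega T_S$ is an algebraic integer.

The denominator of $\nu(x^m)$ is $1-\gamma q^m=1\pm\alpha^{-(2m+1)}$. In the ring of integers of $K$, it divides
$$\alpha^{-2k}-1=\prod_{d\mid k}\Phi_d(\alpha^{-2}),\qquad k=|2m+1| .$$
By (6), the exponents $m$ occurring in row $a$ of $B$ satisfy $k\le2|a-u|$. So the $a$-th inner product in $\Omega'$ clears the denominators of that row, and $\Omega'$ clears those of every minor of $B$. By Lemma 6, $\Omega\Omega'\Delta_n$ is an algebraic integer.

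The Möbius product formula gives $|\Phi_d(y)|\ll\max(1,|y|)^{\varphi(d)}$, uniformly in $d$, for $|y|\le\frac12$ and for $|y|\ge2$. Hence $\Phi_d(q)$ and $\Phi_d(\alpha^{-2})$ have norm $O(\alpha^{2\varphi(d)})$. The product $\Omega\Omega'$ has $O(n^2\log n)$ such factors. By (9) and (8), the sum of $\varphi(d)$ over all of them is
$$\Big(\frac1{24}+\frac{59}{16\pi^2}\Big)n^3+\frac8{\pi^2}\sum_{a<n}(a-u)^2+o(n^3)=\kappa n^3+o(n^3),$$
where
$$\kappa=\frac1{24}+\frac{209}{48\pi^2}=0.4828\ldots<\frac12 .$$
Together with (22), this gives
$$|N_{K/\mathbb Q}(\Omega\Omega'\Delta_n)|\le\alpha^{(2\kappa-1)n^3+o(n^3)}\longrightarrow0 .$$
The norm is an integer, so $\Delta_n=0$ for all large $n$. This contradiction proves the linear independence.

For the Fibonacci numbers, take $\alpha=(1+\sqrt5)/2$ and $\varepsilon=\eta=-1$. ∎
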